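\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\A}{A}
\DeclareMathOperator*{\colim}{colim}

\newcommand\CC{{\mathcal C}}
\newcommand\CD{{\mathcal D}}
\newcommand\CE{{\mathcal E}}
\newcommand\CJ{{\mathcal J}}
\newcommand\CT{{\mathcal T}}
\newcommand\CU{{\mathcal U}}
\newcommand\CV{{\mathcal V}}
\newcommand\D{{\mathbf D}}
\newcommand\Z{{\mathbb Z}}
\newcommand\tk{{\tilde k}}

\begin{document}

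\title[A non--uniqueness theorem]{A non--uniqueness theorem for compactly generated triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a compactly generated triangulated category is not determined by its compact objects, nor by its $\lambda$--compact objects for any prescribed regular cardinal $\lambda$. This answers the general form of Margolis' uniqueness problem in the negative. Our main example has the same $\lambda$--compact objects as the derived category of a commutative dg algebra. Its compact objects have a unique enhancement, while the category itself has none. It is obtained by twisting the composition along an ideal of $\lambda$--phantom maps. We also give tensor triangulated examples. The original conjecture, about the sphere spectrum, is not decided here.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\CT$ and $\CU$ be compactly generated triangulated categories whose subcategories of compact objects are triangle equivalent. Must $\CT$ and $\CU$ be equivalent? The question goes back to Margolis \cite[Chapter 2]{Ma}, who conjectured a positive answer when $\CT$ is the stable homotopy category and $\CU$ carries a compatible smash product. In that case the two categories agree modulo phantom maps \cite[Chapter 5]{Ma}, and their ideals of phantom maps agree too \cite{CS}. The conjecture holds if $\CU$ has a model, by work of Schwede and Shipley \cite{SS,Sch}, and Rickard's theorem \cite{Ri} gives a positive answer when both categories are derived categories of rings. Recently Canonaco, Neeman and Stellari took up the question for weakly approximable categories \cite{CNS1,CNS2}. They pass from a large category to its natural subcategories by triangulated methods, but their passage in the opposite direction uses enhancements and their uniqueness; see the introductions of these two papers.

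We prove that the answer is negative, even if the compact objects have a unique enhancement. For every odd prime $p$ and every regular cardinal $\lambda$ we find a commutative $\mathbb F_p$--algebra $R$, countable if $\lambda=\aleph_0$, with the following property. Let $\Lambda$ be the exterior algebra over $R$ on a generator of degree $-1$. Every compactly generated category which has an enhancement and has the same compact objects as $\D(\Lambda)$ is equivalent to $\D(\Lambda)$, just as for the sphere. Nevertheless there is a compactly generated category which has the same $\lambda$--compact objects as $\D(\Lambda)$ and is not even $\mathbb F_p$--linear (Theorem \ref{main}). Both categories are approximable and coherent. Asking for a tensor product does not restore uniqueness: there are connective commutative ring spectra with inequivalent derived categories whose $\lambda$--compact objects form equivalent tensor triangulated categories (Theorem \ref{tensor}). We stress that neither result decides the case of the sphere spectrum, or the case in which $\CT$ is the derived category of an ordinary ring.

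The question for arbitrary $\lambda$ is suggested by the work of Modoi \cite{Mo}. Building on \cite{N}, he treats the abelianization $\A(\CT)$ as the union of a chain of coreflective subcategories $\A_\lambda(\CT)$. He shows that an exact functor sending coproducts to products is governed by a single member of the chain, and he builds badly behaved non--exact functors from objects killed by the coreflections $R_\lambda$ (see \cite[Theorem 1.6 and Example 1.9]{Mo}). Our modification of the category can also be described in terms of the kernel of $R_\lambda$. The composition of $\CT$ is changed by maps whose images lie in this kernel, so that the chain is unchanged up to the stage $\lambda$. The work consists in keeping the triangulation, and in showing that the change is visible at a later stage.

Triangulated categories without enhancements were first found by Muro, Schwede and Strickland \cite{MSS}, whose example over $\Z/4$ suggested letting $p$ act as a central element of square zero. Further examples appear in \cite{RV,HL}. The closest one known to us is due to Zhang \cite{Z}: for every infinite cardinal $\theta$ there is a nontopological triangulated category whose thick subcategories generated by fewer than $\theta$ objects have dg enhancements. Our problem asks in addition that the enhanced subcategory generate the whole category compactly. At the additive level our twist is a Baer sum of linear extensions in the sense of \cite{BW}.

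There are three sections. In the first we define the twist of a triangulated category, prove that it is triangulated, and compare the $\lambda$--compact objects. In the second we construct the main example. The third is independent of the other two and treats tensor products.

Complexes are graded cohomologically, modules are right modules, and suspension functors are taken to be automorphisms. An \emph{enhancement} of $\CT$ is a stable $\infty$--category whose homotopy category is triangle equivalent to $\CT$; a dg or model categorical enhancement gives rise to one. If $\CT$ is compactly generated and $\lambda$ is regular, then $\CT^\lambda$ is the smallest thick subcategory which contains the compact objects and is closed under coproducts of fewer than $\lambda$ objects. Thus $\CT^{\aleph_0}=\CT^c$.

\section{Twisted triangulated categories}

Fix a prime $p$, and put $k=\Z/p$ and $\tk=\Z/p^2$. Projective $\tk$--modules are free, and free $\tk$--modules are injective. For a free $\tk$--module $V$ we call $\bar V=V/pV$ its \emph{reduction}. A \emph{lift} of a diagram of vector spaces is a diagram of free $\tk$--modules with an identification of its reduction with the given diagram. For $u:\bar V\to\bar W$ we write $pu:V\to W$ for $p$ times any lift of $u$. The assignment $u\mapsto pu$ is a bijection onto the set of maps $V\to W$ with zero reduction.

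A map of free $\tk$--modules is \emph{regular} if its image is a direct summand. A \emph{chain} is a finite or infinite sequence of composable maps. An \emph{interval} is a chain consisting of finitely many consecutive copies of $\tk$, joined by identity maps, and of zeros elsewhere. A chain is \emph{split} if it is isomorphic to a direct sum of intervals. All maps in a split chain are regular.

\begin{lemma}\label{chains}
\begin{itemize}
\item[{\rm(a)}] A complex of free $\tk$--modules with regular differentials is split. So is a chain $U\xrightarrow{f}V\xrightarrow{g}W$ in which $f$, $g$ and $gf$ are regular.
\item[{\rm(b)}] Every complex of vector spaces, and every chain of two linear maps, has a split lift.
\item[{\rm(c)}] Every morphism between the reductions of two split chains lifts to a morphism of chains. In particular, two split lifts of the same chain are related by an isomorphism which reduces to the identity.
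\end{itemize}
\end{lemma}

\begin{proof}
(a) In a complex with regular differentials, the boundaries and the cycles are direct summands of each term, and choosing complements gives the decomposition. In the second case $\Img gf$ is free, so $\Img f=V_1\oplus V_2$ with $V_2=\Img f\cap\Ker g$. Free submodules being summands, we may write $\Ker g=V_2\oplus V_3$ and $V=V_1\oplus V_2\oplus V_3\oplus V_4$. Then $U\cong\Ker f\oplus V_1\oplus V_2$ and $W\cong V_1\oplus V_4\oplus\Coker g$, compatibly with the maps.

(b) The same decompositions exist over $k$, and intervals lift.

(c) The morphisms from the interval supported on $[a,b]$ to the one supported on $[c,d]$ form a copy of $\tk$ if $c\leq a\leq d\leq b$, and vanish otherwise. The same rule holds over $k$. Since intervals are finitely generated, surjectivity of reduction passes to direct sums. Finally, a map of free $\tk$--modules with invertible reduction is invertible.
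\end{proof}

The next lemma is needed for the octahedral axiom. It is an instance of the familiar description of modules over special biserial algebras (compare \cite{BR}); we give a proof valid in arbitrary dimension.

\begin{lemma}\label{bases}
Consider linear maps of $k$--vector spaces
\[M_n\xrightarrow{a_n}U_n\xrightarrow{b_n}M_{n+1},\qquad
M_n\xrightarrow{c_n}V_n\xrightarrow{d_n}M_{n+1}\qquad(n\in\Z)\]
such that $b_na_n=d_nc_n$, $a_{n+1}b_n=0$ and $c_{n+1}d_n=0$. There are bases of all these spaces such that each of the maps sends every basis vector to a basis vector or to zero.
\end{lemma}

\begin{proof}
Put $\delta_n=b_na_n=d_nc_n$. Then $\delta_{n+1}b_n$, $\delta_{n+1}d_n$, $a_{n+1}\delta_n$ and $c_{n+1}\delta_n$ all vanish. Choose decompositions
\[M_n=N_n\oplus\Ker\delta_n,\qquad\Ker\delta_{n+1}=\delta_nN_n\oplus M'_{n+1},\]
and put $U'_n=b_n^{-1}(M'_{n+1})$ and $V'_n=d_n^{-1}(M'_{n+1})$. We have $U_n=a_nN_n\oplus U'_n$ and $V_n=c_nN_n\oplus V'_n$. Hence the diagram is the direct sum of the primed subdiagram and of the commutative squares of isomorphisms with vertices $N_n$, $a_nN_n$, $c_nN_n$, $\delta_nN_n$. For such a square we transport a basis of $N_n$. We may therefore assume that all $\delta_n$ vanish.

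The space $M_n$ contains the two flags $\Img b_{n-1}\subseteq\Ker a_n$ and $\Img d_{n-1}\subseteq\Ker c_n$. Any two finite flags $(F_i)$ and $(G_j)$ have a common adapted basis: after adding $0$ and the whole space to both, take bases of complements of $(F_{i-1}\cap G_j)+(F_i\cap G_{j-1})$ in $F_i\cap G_j$. Choose such a basis in every $M_n$. The nonzero images under $a_n$ of the basis vectors form a basis of $\Img a_n\subseteq\Ker b_n$. Extend it to a basis of $\Ker b_n$, and add one preimage of each basis vector of $M_{n+1}$ lying in $\Img b_n$. This is the required basis of $U_n$. Do the same for $V_n$.
\end{proof}

Let $\CV$ be the category of $\Z$--graded $k$--vector spaces, with $(\Sigma V)^n=V^{n+1}$. The preceding terminology applies degreewise to graded modules. We identify a sequence $U\to V\to W\to\Sigma U$ of graded modules with the chain
\[\cdots\to U^n\to V^n\to W^n\to U^{n+1}\to\cdots.\]

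Let $\CT$ be a triangulated category. A \emph{twisting datum} on $\CT$ consists of an additive functor $m:\CT\to\CV$ commuting with $\Sigma$, and of additive maps
\[w:\CV(mX,mY)\to\CT(X,Y)\qquad(X,Y\in\CT),\]
subject to the following conditions:
\begin{itemize}
\item[W1.] $w(m(g)\,u\,m(f))=g\,w(u)f$ whenever this makes sense.
\item[W2.] $w(\Sigma u)=\Sigma w(u)$.
\item[W3.] $m(w(u))=0$.
\end{itemize}
By W1 and W3 the maps $w(u)$ form an ideal of square zero.

Define an additive category $\tilde\CT$ as follows. An object is a pair $(X,V)$, where $X\in\CT$ and $V$ is a lift of $mX$. A morphism is a pair $(f,\tilde f)$, where $f$ is a morphism of $\CT$ and $\tilde f$ lifts $m(f)$. By W1--W3 the pairs $(w(u),-pu)$ form a $\Sigma$--stable ideal $\CJ$. The \emph{twist} of $\CT$ is
\[\CT^w=\tilde\CT/\CJ.\]
Writing $[f,\tilde f]$ for the class of $(f,\tilde f)$, we have
\begin{equation}\label{exchange}
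[f,\tilde f+pu]=[f+w(u),\tilde f].
\end{equation}
For $\phi=[f,\tilde f]$ the map $m(\phi)=m(f)$ is well defined. From \eqref{exchange} and the injectivity of $u\mapsto pu$ we get:
\begin{itemize}
\item[$(*)$] For every morphism $\phi$ of $\CT^w$ and every lift $\tilde f$ of $m(\phi)$ there is exactly one $f$ with $\phi=[f,\tilde f]$.
\end{itemize}

A \emph{standard triangle} in $\CT^w$ is a triangle $([f,\tilde f],[g,\tilde g],[h,\tilde h])$ such that $(f,g,h)$ is distinguished in $\CT$ and $(\tilde f,\tilde g,\tilde h)$ is a complex with regular differentials. We call a triangle \emph{distinguished} if it is isomorphic to a standard one.

\begin{theorem}\label{twist}
For every twisting datum, $\CT^w$ is a triangulated category.
\end{theorem}

\begin{proof}
TR1. The triangle of an identity map is standard. Given $\phi$, use Lemma \ref{chains}(b) and $(*)$ to write $\phi=[f,\tilde f]$ with $\tilde f$ regular. Complete $f$ to a distinguished triangle of $\CT$. Its image under $m$ is a complex, which has a split lift. By Lemma \ref{chains}(c) we may transport this lift along an isomorphism so that its first map is $\tilde f$. This is a standard triangle on $\phi$.

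TR2. Standard triangles are stable under rotation in both directions.

TR3. Consider standard triangles $([f_i,\tilde f_i],[g_i,\tilde g_i],[h_i,\tilde h_i])$, $i=1,2$, and morphisms $\alpha,\beta$ with $\beta[f_1,\tilde f_1]=[f_2,\tilde f_2]\alpha$. By Lemma \ref{chains}(c), the maps $m(\alpha)$ and $m(\beta)$ have lifts $\tilde a,\tilde b$ with $\tilde b\tilde f_1=\tilde f_2\tilde a$. Write $\alpha=[a,\tilde a]$ and $\beta=[b,\tilde b]$. The uniqueness in $(*)$ gives $bf_1=f_2a$, so there is a morphism of triangles $(a,b,c)$ in $\CT$. Its image under $m$ lifts to a chain map $(a',b',c')$, again by Lemma \ref{chains}. Thus $([a,a'],[b,b'],[c,c'])$ is a morphism of triangles in $\CT^w$. After subtracting it, we may assume that $m(\alpha)=0$ and $m(\beta)=0$.

In this case we repeat the argument with $\tilde a=0$ and $\tilde b=0$. We obtain a morphism of triangles $(a,b,c)$ in $\CT$ with $\alpha=[a,0]$ and $\beta=[b,0]$. Since $m(a)$ and $m(b)$ vanish, $m(c)$ is induced by a map $\Coker m(g_1)\to\Ker m(h_2)$. By regularity, $\Coker\tilde g_1$ and $\Ker\tilde h_2$ are lifts of these two spaces. Hence $m(c)$ has a lift $\tilde c$ with $\tilde c\tilde g_1=0$ and $\tilde h_2\tilde c=0$, and $[c,\tilde c]$ completes $(\alpha,\beta)$ to a morphism of triangles.

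TR4. In the presence of the other axioms, it suffices to construct one octahedron on each composable pair $\phi,\psi$. Choose a split lift $(\tilde f,\tilde g)$ of $(m(\phi),m(\psi))$, and write $\phi=[f,\tilde f]$ and $\psi=[g,\tilde g]$. An octahedron on $f,g$ in $\CT$ consists of distinguished triangles
\begin{align*}
&X\xrightarrow{f}Y\xrightarrow{i}C\xrightarrow{rs}\Sigma X,
&&X\xrightarrow{gf}Z\xrightarrow{q}D\xrightarrow{r}\Sigma X,\\
&Y\xrightarrow{g}Z\xrightarrow{tq}E\xrightarrow{l}\Sigma Y,
&&C\xrightarrow{s}D\xrightarrow{t}E\xrightarrow{(\Sigma i)l}\Sigma C,
\end{align*}
with $si=qg$ and $lt=(\Sigma f)r$. Applying $m$ to the eight maps $f,g,i,q,r,s,t,l$ gives a diagram as in Lemma \ref{bases}. Explicitly, $M_{2n}=(mY)^n$, $M_{2n+1}=(mD)^n$ and
\[(U_{2n},V_{2n},U_{2n+1},V_{2n+1})=((mC)^n,(mZ)^n,(mE)^n,(mX)^{n+1})\]
for even $n$, while $U$ and $V$ are interchanged for odd $n$. The zero relations come from $if=0$, $ts=0$, $(\Sigma g)l=0$ and $rq=0$.

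Lift this diagram to the free $\tk$--modules on the bases given by the lemma. Every composite in the lifted diagram sends basis vectors to basis vectors or to zero. Therefore every composite is regular, and two composites are equal, or one is zero, as soon as this is true over $k$. So the four triangles lift to complexes with regular differentials, and the two commutativity relations lift as well. The lifted pair over $(m(f),m(g))$ is split by Lemma \ref{chains}(a). By part (c) we may assume that it is $(\tilde f,\tilde g)$. Pairing the octahedron of $\CT$ with this lift gives an octahedron of standard triangles on $\phi,\psi$.
\end{proof}

Now let $\CT$ be compactly generated. As in \cite[Section 2]{Mo}, we denote by $H:\CT\to\A(\CT)$ the Yoneda embedding into the abelian category of finitely presented functors, and by $R_\lambda:\A(\CT)\to\A_\lambda(\CT)$ the restriction to $\CT^\lambda$. Its target is the category of contravariant additive functors on $\CT^\lambda$ which send coproducts of fewer than $\lambda$ objects to products. A morphism $f$ is \emph{$\lambda$--phantom} if $\Img H(f)$ lies in $\Ker R_\lambda$, that is, if $\CT(C,f)=0$ for all $C\in\CT^\lambda$.

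\begin{proposition}\label{stages}
Let $(m,w)$ be a twisting datum on a compactly generated category $\CT$. Suppose that $m$ preserves coproducts and that every $w(u)$ is $\lambda$--phantom. Then $\CT^w$ is compactly generated, and for every regular $\kappa\leq\lambda$ the assignment $(X,V)\mapsto X$ induces a triangle equivalence $(\CT^w)^\kappa\simeq\CT^\kappa$.
\end{proposition}

\begin{proof}
Coproducts exist in $\tilde\CT$ and are computed componentwise. The group of morphisms in $\CJ$ from $(X,V)$ to $(Y,W)$ is naturally isomorphic to $\CV(mX,mY)$, which sends coproducts in the first variable to products. So these coproducts remain coproducts in $\CT^w$.

If $C\in\CT^\lambda$, then $w$ vanishes on $\CV(mC,mY)$ for every $Y$. By \eqref{exchange} we obtain bijections
\begin{equation}\label{homs}
\CT^w((C,V),(Y,W))\to\CT(C,Y),\qquad[f,\tilde f]\mapsto f,
\end{equation}
compatible with composition. Let $\CC_\kappa$ be the full subcategory of pairs $(C,V)$ with $C\in\CT^\kappa$. It is closed under isomorphisms: if $[f,\tilde f]$ is invertible, then $f$ is invertible modulo an ideal of square zero, hence invertible. By the construction of cones and coproducts, $\CC_\kappa$ is a triangulated subcategory closed under coproducts of fewer than $\kappa$ objects. By \eqref{homs}, the projection $\CC_\kappa\to\CT^\kappa$ is a triangle equivalence. In particular idempotents split in $\CC_\kappa$, so it is thick.

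It also follows from \eqref{homs} that the objects of $\CC_{\aleph_0}$ are compact and that only zero objects receive no nonzero maps from them. Thus $\CT^w$ is compactly generated and $(\CT^w)^c=\CC_{\aleph_0}$, since the compact objects form the thick closure of any set of compact generators \cite[Lemma 2.2]{N92}. Consequently $(\CT^w)^\kappa\subseteq\CC_\kappa$. Equality follows by projecting to $\CT^\kappa$ and using the minimality of that category.
\end{proof}

\section{Two categories with the same compact objects}

In this section we construct a twisting datum on a derived category which satisfies the hypotheses of Proposition \ref{stages}, and we show that it changes the category. The prime $p$ is now odd, and $\lambda$ is a regular cardinal. A subset of $\lambda$ is \emph{small} if it has fewer than $\lambda$ elements.

Let $S=\bigcup_nk[x^{1/p^n},y^{1/p^n}]$. Let $R\subseteq\prod_{i<\lambda}S$ be the ring of families which, outside a small set, are constant with value in $k$. It is perfect, meaning that its Frobenius map is bijective, and it is countable if $\lambda=\aleph_0$. The families with small support form an ideal $J$, and we regard $k$ as the $R$--module $R/J$. The idempotents $\varepsilon\in1+J$ form a $\lambda$--directed set, and
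\begin{equation}\label{colim}
k=\colim_\varepsilon R\varepsilon,
\end{equation}
the transition maps being the projections. In particular $k$ is flat over $R$, and $J\otimes_Rk=0$.

Choose $\Omega\subseteq\lambda$ such that neither $\Omega$ nor its complement is small, and let $\chi\in\prod_{i<\lambda}S$ be its characteristic function. Then $N=R+k\chi$ is an $R$--submodule of the product, and there is an exact sequence of flat $R$--modules
\begin{equation}\label{ext}
0\to R\to N\xrightarrow{q}k\to0,\qquad q(\chi)=1.
\end{equation}

For a commutative $k$--algebra $Q$ we write $Q[e]$ for the dg algebra $Q\oplus Qe$ with $e$ of degree $-1$, $e^2=0$ and zero differential. Put
\[\Gamma=k[e],\qquad\Lambda=R[e],\qquad\CT=\D(\Lambda).\]
For $X\in\CT$ let $X_\infty=X\otimes_Rk$. This is an object of $\D(\Gamma)$, which we also regard as an object of $\CT$ by restriction along $\Lambda\to\Gamma$. Let $\eta_X:X\to X_\infty$ be the projection. Tensoring with \eqref{ext} gives distinguished triangles
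\begin{equation}\label{theta}
X\to X\otimes_RN\xrightarrow{1\otimes q}X_\infty\xrightarrow{\theta_X}\Sigma X,
\end{equation}
natural in $X\in\CT$. As suspension changes the sign of the differential, $\theta_{\Sigma X}=-\Sigma\theta_X$.

\begin{lemma}\label{phantom}
For $C\in\CT^\lambda$ we have $\CT(C,X_\infty)=\colim_\varepsilon\CT(C,X)\varepsilon$. Moreover $\theta_X$ is $\lambda$--phantom.
\end{lemma}

\begin{proof}
The objects $C$ such that $\CT(C,-)$ commutes with $\lambda$--directed colimits of dg modules form a thick subcategory. It contains $\Lambda$ and is closed under coproducts of fewer than $\lambda$ objects. So the first claim follows from \eqref{colim}. It implies that every map $C\to X_\infty$ factors through $\eta_X$. But $\eta_X$ is the composite of $-\otimes\chi:X\to X\otimes_RN$ with $1\otimes q$, so $\theta_X\eta_X=0$.
\end{proof}

The map $\theta$ has degree $1$, and we compensate for this with a map of degree $-1$ in $\D(\Gamma)$. For $Z\in\D(\Gamma)$ put
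\[\mu Z=H^*Z/\{h\in H^*Z\mid he=0\}\in\CV.\]
For $V\in\CV$ let $V\Gamma=V\otimes_k\Gamma$, with zero differential, so that $\mu(V\Gamma)=V$. This module is induced from $k$. It is also coinduced, being isomorphic to $\Hom_k(\Gamma,\Sigma V)$. Hence taking cohomology gives bijections
\begin{equation}\label{free}
\begin{split}
\D(\Gamma)(V\Gamma,Z)&\cong\Hom_\Gamma(V\Gamma,H^*Z),\\
\D(\Gamma)(Z,V\Gamma)&\cong\Hom_\Gamma(H^*Z,V\Gamma).
\end{split}
\end{equation}
A linear section of $H^*Z\to\mu Z$ embeds $(\mu Z)\Gamma$ in $H^*Z$, and this embedding splits because coinduced modules are injective. So we may choose morphisms
\[\sigma_Z:(\mu Z)\Gamma\to Z,\qquad\rho_Z:Z\to(\mu Z)\Gamma\]
which $\mu$ sends to the identity. Let $\tau_V:V\Gamma\to\Sigma^{-1}V\Gamma$ be the $\Gamma$--linear map with $\tau_V(v)=(-1)^{|v|}ve$ for homogeneous $v\in V$. For $u:\mu Z\to\mu Z'$ define
\[z(u)=\Sigma^{-1}\sigma_{Z'}\circ\tau_{\mu Z'}\circ u\Gamma\circ\rho_Z:Z\to\Sigma^{-1}Z'.\]
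Finally, for $X,Y\in\CT$ put $mX=\mu(X_\infty)$, and for $u:mX\to mY$ let $w(u)$ be the composite
\[X\xrightarrow{\eta_X}X_\infty\xrightarrow{z(u)}\Sigma^{-1}Y_\infty\xrightarrow{\theta_{\Sigma^{-1}Y}}Y.\]

\begin{lemma}\label{datum}
The pair $(m,w)$ is a twisting datum on $\CT$. The functor $m$ preserves coproducts, and every $w(u)$ is $\lambda$--phantom.
\end{lemma}

\begin{proof}
If $s:V\Gamma\to Z$ satisfies $\mu(s)=0$, then $H^*(s)(v)e=0$ for all $v\in V$, so $\Sigma^{-1}s\circ\tau_V=0$ by \eqref{free}. If $r:Z\to V\Gamma$ satisfies $\mu(r)=0$, then $H^*(r)$ takes values in $Ve$, so $\tau_Vr=0$, again by \eqref{free}. As $\tau$ is natural in $V$, it follows that $z(u)$ does not depend on the choices of $\sigma$ and $\rho$.

For a morphism $g:Z\to Z'$, the functor $\mu$ kills both $g\sigma_Z-\sigma_{Z'}\circ\mu(g)\Gamma$ and $\rho_{Z'}g-\mu(g)\Gamma\circ\rho_Z$. The same two observations therefore give
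\[z(\mu(g)\,u\,\mu(f))=\Sigma^{-1}g\circ z(u)\circ f,\]
and W1 follows from the naturality of $\eta$ and $\theta$. Since $\tau_{\Sigma V}=-\Sigma\tau_V$, we have $z(\Sigma u)=-\Sigma z(u)$. This sign cancels the one for $\theta$, which proves W2. By Lemma \ref{phantom}, $w(u)$ is $\lambda$--phantom. In particular it is zero on cohomology, and W3 follows because $H^*(X_\infty)=H^*X\otimes_Rk$. The assertion about coproducts is clear.
\end{proof}

We want an object on which $w(1)\neq0$. The source of such an object is that $z(1)$, although natural on $\D(\Gamma)$, is no longer natural after extending scalars to $S$. The phenomenon is akin to the non--additivity of traces observed by Ferrand \cite{Fe}.

For a map $t:V^0\to V^2$ of $Q$--modules, let $\langle t\rangle$ be the dg $Q[e]$--module $(V^0\oplus V^2)\otimes_k\Gamma$, with $V^i$ in degree $i$, with $dv=t(v)e$ for $v\in V^0$, and with $dV^2=0$. A commutative square of $Q$--modules induces a morphism between such dg modules. Consider the Koszul complex
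\[S\xrightarrow{a}S^2\xrightarrow{b}S,\qquad a(1)=(-y,x),\quad b(r,s)=xr+ys,\]
and the map $t:k\oplus k^2\to k^2\oplus k$ given by $t(u,v)=(v,0)$. Put $P=\langle t\rangle\in\D(\Gamma)$. A subscript $S$ or $R$ will denote extension of scalars from $k$. Define morphisms
\[\langle a\rangle\xrightarrow{g}P_S\xrightarrow{f}\langle b\rangle\]
by their components in degrees $0$ and $2$:
\begin{align*}
g^0(u)&=(u,au),&f^0(u,v)&=v-au,\\
g^2(v)&=(v,bv),&f^2(v,s)&=bv-s.
\end{align*}
Since $ba=0$, we have $tg^0=g^2a$ and $bf^0=f^2t$. Clearly $fg=0$.

\begin{lemma}\label{koszul}
Let $z=z(1_{\mu P})$. Then $\Sigma^{-1}f\circ z_S\circ g\neq0$ in $\D(S[e])$.
\end{lemma}

\begin{proof}
We have $P=\Gamma\oplus\langle1_{k^2}\rangle\oplus\Sigma^{-2}\Gamma$, and $e$ kills the cohomology of the middle summand. Hence $z$ sends $(u,v)$ in degree $0$ to $(u,0)e$, and $(v,s)$ in degree $2$ to $(0,s)e$. The composite in question is thus
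\[u\mapsto-(au)e\quad(u\in S),\qquad v\mapsto-(bv)e\quad(v\in S^2).\]
Suppose that it vanishes in the derived category. As $\langle a\rangle$ is semifree, it equals $hd-dh$ for an $S[e]$--linear map $h:\langle a\rangle\to\langle b\rangle$ of degree $-2$; the minus sign is the sign of the differential of $\Sigma^{-1}\langle b\rangle$. For degree reasons $h$ is just a matrix $S^2\to S^2$. Evaluating at $u$ and at $v$ gives $ha=-a$ and $bh=b$, that is,
\[(1+h)a=0,\qquad b(1-h)=0.\]
The sequence $x,y$ is regular in $S$, so the coefficients of any linear relation between $x$ and $y$ lie in the ideal $(x,y)$. Hence all entries of $1+h$ and of $1-h$ lie in this proper ideal. Their sum is twice the identity matrix, which is a contradiction because $p$ is odd.
\end{proof}

\begin{proposition}\label{nonzero}
There is $X\in\CT$, with bounded cohomology, such that $w(1_{mX})\neq0$.
\end{proposition}

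\begin{proof}
The ideal $J$ is an $S$--module under the diagonal action, which commutes with the action of $R$. So $g$ induces a map of dg $\Lambda$--modules
\[\langle a\rangle\otimes_SJ\to P\otimes_kJ\subseteq P_R.\]
Let $X$ be its cone and $F:P_R\to X$ the canonical map. Since $J\otimes_Rk=0$, the map $F_\infty$ identifies $P$ with $X_\infty$. For $i<\lambda$, multiplication by the idempotent of $R$ supported at $i$ is a triangle functor $(-)_i:\CT\to\D(S[e])$, and $X_i$ is the cone of $g$. Therefore
\begin{equation}\label{cone}
F_ig=0,\quad\text{and $f$ factors through $F_i$.}
\end{equation}

Suppose that $w(1_{mX})=0$. By the triangle \eqref{theta} for $\Sigma^{-1}X$, there is a morphism $\xi:X\to\Sigma^{-1}X\otimes_RN$ with $(1\otimes q)\xi=z\eta_X$. The vector space $N\otimes_Rk=N/J$ has the basis $\chi,1-\chi$, which $q$ sends to $1,-1$. Hence in $\D(\Gamma)$ we have
\[\xi_\infty=\zeta\otimes\chi+\zeta'\otimes(1-\chi),\qquad\zeta-\zeta'=z,\]
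for some $\zeta,\zeta':P\to\Sigma^{-1}P$. As $P$ is semifree, we may represent $\zeta$ and $\zeta'$ by maps of dg modules. The same formula $\zeta\otimes\chi+\zeta'\otimes(1-\chi)$ then defines a $\Lambda$--linear map
\[\beta:P_R\to\Sigma^{-1}P\otimes_kN=\Sigma^{-1}P_R\otimes_RN.\]
The morphisms $\xi F$ and $(\Sigma^{-1}F\otimes1)\beta$ agree after applying $(-)_\infty$. Their source is compact, so by Lemma \ref{phantom} their difference is killed by an idempotent $\varepsilon\in1+J$.

By the choice of $\Omega$, there are $i\in\Omega$ and $j\notin\Omega$ at which $\varepsilon$ takes the value $1$. We have $N_i=N_j=S$, $\chi_i=1$ and $\chi_j=0$. Thus
\[\xi_iF_i=\Sigma^{-1}F_i\circ\zeta_S,\qquad\xi_jF_j=\Sigma^{-1}F_j\circ\zeta'_S.\]
Composing with $g$ and using \eqref{cone}, we find that $\Sigma^{-1}f\circ\zeta_S\circ g$ and $\Sigma^{-1}f\circ\zeta'_S\circ g$ both vanish. Their difference is nonzero by Lemma \ref{koszul}, a contradiction.
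\end{proof}

Next we show that nothing new can occur among enhanced categories. The argument is the usual one with Postnikov invariants, as in \cite{DS}. This is the only place where we need $R$ to be perfect.

\begin{lemma}\label{rigid}
Up to equivalence there is only one associative ring spectrum whose homotopy ring is $R\oplus Re$, with $e$ central in $\pi_1$. Consequently any two enhancements of $\CT^c$ are equivalent, and a compactly generated category $\CU$ which has an enhancement and satisfies $\CU^c\simeq\CT^c$ is triangle equivalent to $\CT$.
\end{lemma}

\begin{proof}
We identify $R$ with its Eilenberg--Mac Lane spectrum and put $R^e=R\otimes_{\mathbb S}R$. By \cite[Corollary 7.4.1.28 and Theorem 7.3.5.1]{L}, such a ring spectrum is the square--zero extension of $R$ associated with an $R^e$--linear map $\fib(R^e\to R)\to\Sigma^2R$. The homotopy classes of these maps form the group
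\[\Ext^3_{R^e}(R,R)\cong\Ext^3_R(\THH(R),R).\]
For a perfect $\mathbb F_p$--algebra, B\"okstedt periodicity says that $\pi_*\THH(R)$ is a polynomial ring over $R$ on a class of degree $2$. This is \cite[Theorem 6.1]{BMS}, as $\THH(R)$ is already $p$--complete. So $\THH(R)$ is a sum of even suspensions of $R$, and the group vanishes.

In any enhancement of $\CT^c$ or of $\CU$, the object corresponding to $\Lambda$ therefore has the same endomorphism ring spectrum. By Morita theory \cite[Theorem 7.1.2.1]{L}, the enhancement is the category of perfect modules, respectively of all modules, over this ring spectrum. In the second case we use that coproducts in the homotopy category are coproducts in the enhancement, which is then presentable by \cite[Corollary 1.4.4.2]{L}.
\end{proof}

\begin{theorem}\label{main}
Let $p$ be an odd prime and $\lambda$ a regular cardinal. Let $\Lambda=R[e]$ be the commutative dg $\mathbb F_p$--algebra defined above, which is countable if $\lambda=\aleph_0$. There is a compactly generated triangulated category $\CU$ with the following properties:
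\begin{itemize}
\item[{\rm(i)}] There are triangle equivalences $\CU^\kappa\simeq\D(\Lambda)^\kappa$ for all regular $\kappa\leq\lambda$. In particular $\CU^c\simeq\D(\Lambda)^c$.
\item[{\rm(ii)}] Some identity morphism of $\CU$ is not killed by $p$. Hence $\CU$ and $\D(\Lambda)$ are not equivalent, even as categories.
\item[{\rm(iii)}] The category $\CU^c$ has a unique enhancement, and $\CU$ has none.
\end{itemize}
\end{theorem}

\begin{proof}
Take $\CU=\CT^w$. By Lemma \ref{datum}, Theorem \ref{twist} and Proposition \ref{stages}, it is a compactly generated triangulated category satisfying (i). Let $X$ be as in Proposition \ref{nonzero}, and let $V$ be a lift of $mX$. By \eqref{exchange},
\[p\cdot1_{(X,V)}=[0,p\cdot1_V]=[w(1_{mX}),0],\]
which is nonzero by $(*)$. On the other hand $p$ kills every morphism of $\D(\Lambda)$, and an equivalence between additive categories is additive. This proves (ii). Now (iii) follows from Lemma \ref{rigid}.
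\end{proof}

The category $\A_\kappa(\CU)$ depends only on $\CU^\kappa$, while $\A(\CU)$ contains $\CU$. In the language of \cite{Mo} we obtain:

\begin{corollary}
For every regular cardinal $\lambda$ there are two compactly generated triangulated categories whose abelianizations are inequivalent, although the members $\A_\kappa$ of their chains are equivalent for all $\kappa\leq\lambda$.
\end{corollary}

\begin{remark}
The example lies within the setting of \cite{CNS1,CNS2}. Both $\CT$ and $\CU$ have a compact generator $G$ with $\Hom(G,\Sigma^nG)=0$ for $n>0$, so both are approximable \cite{NA}. The object of Proposition \ref{nonzero} is bounded. Thus none of $\CU^b$, $\CU^-$, $\CU^+$ is $\mathbb F_p$--linear, and none is equivalent to its counterpart in $\CT$.

Moreover $R$ is coherent. Indeed, the relations among $n$ elements of a polynomial ring in two variables over $k$ form a projective, hence free, module of rank at most $n$. By flatness the same holds in $S$. So the relations among $n$ elements of $R$ have $n$ generators, chosen coordinatewise and constant outside a small set. It follows that compact objects of $\CT$ and of $\CU$ have finitely presented cohomology $\Hom(G,\Sigma^n-)$. Conversely, an object whose cohomology is bounded above and finitely presented in each degree is approximated by compact objects, by attaching finitely many cells in each degree. These objects therefore make up $\CT^-_c$ and $\CU^-_c$, which are stable under truncation. Thus both categories are coherent in the sense of \cite{CNS1}.
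\end{remark}

\section{Categories with a tensor product}

The category $\CU$ of Theorem \ref{main} has no biadditive tensor product with compact unit, since $p$ would then kill all its morphisms. Margolis' axioms include such a product, so we give a second example. Here both categories have enhancements, but the rings are uncountable. For a commutative, that is $E_\infty$, ring spectrum $E$ we write $\D(E)$ for the homotopy category of $E$--modules. Its unit is a compact generator, and $\D(E)^\lambda$ is a tensor triangulated subcategory.

Extension of scalars makes $\Phi(E)=\D(E)^\lambda$ a functor from the $\infty$--category of commutative ring spectra to the $(2,1)$--category of essentially small tensor triangulated categories, with exact symmetric monoidal functors and their isomorphisms.

\begin{lemma}\label{cont}
Let $\lambda$ be an uncountable regular cardinal and $E=\colim_{i<\lambda}E_i$. Then the canonical functor $\colim_{i<\lambda}\Phi(E_i)\to\Phi(E)$ is an equivalence.
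\end{lemma}

\begin{proof}
Let $X,Y\in\Phi(E_i)$. As in Lemma \ref{phantom}, maps out of $X$ commute with $\lambda$--directed colimits of modules. Hence
\begin{align*}
\D(E)(X\otimes_{E_i}E,Y\otimes_{E_i}E)&=\colim_{j\geq i}\D(E_i)(X,Y\otimes_{E_i}E_j)\\
&=\colim_{j\geq i}\D(E_j)(X\otimes_{E_i}E_j,Y\otimes_{E_i}E_j),
\end{align*}
and the functor is fully faithful. Its essential image is a triangulated subcategory containing $E$. It is closed under coproducts of fewer than $\lambda$ objects, because any such family comes from a single $\Phi(E_i)$. Having countable coproducts, it is thick \cite[Proposition 1.6.8]{N}. So it is all of $\Phi(E)$.
\end{proof}

\begin{theorem}\label{tensor}
For every regular cardinal $\lambda$ there are connective commutative ring spectra $E$ and $E'$, algebras over any prescribed field, such that $\D(E)^\lambda$ and $\D(E')^\lambda$ are equivalent as tensor triangulated categories, whereas $\D(E)$ and $\D(E')$ are not equivalent as triangulated categories.
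\end{theorem}

\begin{proof}
A tensor triangulated equivalence preserves the unit, so it restricts to the $\kappa$--compact objects for every regular $\kappa\leq\lambda$. We may therefore assume $\lambda\geq\aleph_2$.

Let $Q$ be a valuation domain containing the given field, whose value group has cofinality $\lambda$. For instance, take as value group $\bigoplus_{i<\lambda}\Z$, ordered by the sign of the last nonzero coordinate. The fraction field $K$ is the union of a chain $(K_i)_{i<\lambda}$ of free $Q$--modules of rank one, and is not generated by fewer than $\lambda$ elements. By a theorem of Kaplansky and Osofsky, the fraction field of a valuation domain has projective dimension at most $n+1$ only if it is generated by at most $\aleph_n$ elements; see \cite{O} and \cite[Chapter VI]{FS}. So there are a $Q$--module $L$ and a nonzero class in $\Ext^3_Q(K,L)$. We regard this class as a morphism $c:\Sigma K\to\Sigma^4L$ in the derived $\infty$--category $\CD$ of $Q$.

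For an object $\gamma:W\to\Sigma^4L$ of the slice $\CD_{/\Sigma^4L}$, let $E(\gamma)=Q\oplus\fib(\gamma)$ be the trivial square--zero extension. This is a functor to commutative $Q$--algebras, and it preserves directed colimits. Put
\[E=E(c),\qquad E'=E(0:\Sigma K\to\Sigma^4L).\]
Both have $\pi_0=Q$, $\pi_1=K$, $\pi_3=L$, and no other homotopy.

Let $\CE\to\lambda$ be the pullback of the right fibration $\CD_{/\Sigma^4L}\to\CD$ along $i\mapsto\Sigma K_i$. Its fibre over $i$ is the space of maps $\Sigma K_i\to\Sigma^4L$, which is $2$--connected because $K_i\cong Q$. For $i\leq j$, the space of maps in $\CE$ from an object over $i$ to an object over $j$ is a space of paths between two points of this fibre, so it is nonempty and simply connected. For $i>j$ it is empty. Thus the homotopy $2$--category of $\CE$ is equivalent to the ordered set $\lambda$, and every functor from $\CE$ to a $(2,1)$--category factors, up to equivalence, through $\lambda$. This applies to $\gamma\mapsto\Phi(E(\gamma))$. The restrictions of $c$ and of $0$ to the modules $\Sigma K_i$ are two sections of $\CE\to\lambda$, and they therefore give equivalent diagrams of tensor triangulated categories. By Lemma \ref{cont} the colimits of these diagrams are $\Phi(E)$ and $\Phi(E')$. This proves the first assertion.

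Suppose that there is a triangle equivalence $\D(E')\to\D(E)$. It takes $E'$ to a compact object $G$ with $\End(G)\cong Q$ and $\Hom(G,\Sigma^nG)=0$ for $n>0$. Since $E$ is connective and $Q$ is local, $G$ has a finite minimal cell structure: its cells give a basis of $\pi_*(G\otimes_E\ell)$, where $\ell$ is the residue field of $Q$. Let $r\leq s$ be the lowest and highest dimensions of the cells. Collapsing onto a top cell and then including a bottom cell gives a map $G\to\Sigma^sE\to\Sigma^{s-r}G$ which is nonzero after tensoring with $\ell$. So $r=s$, and $G\cong\Sigma^rE$ because $G$ is indecomposable. After a shift we may assume that the equivalence takes $E'$ to $E$.

Consider the following property of an object $G$ in a triangulated category: some nonzero map $\Sigma G\to G$ factors through an object $W$ such that every nonzero element of $\End(G)$ acts bijectively on $\Hom(\Sigma^nG,W)$ for all $n$. The object $E'$ has this property, with $W=\Sigma K\otimes_QE'$, because $\Sigma K$ is a direct summand of the $Q$--module $E'$. Hence $E$ has it too. So there is a map $W\to E$, nonzero on $\pi_1$, where the homotopy groups of $W$ are $K$--vector spaces. As a $Q$--module $W$ is a sum of suspensions of $K$. We obtain a $Q$--linear map
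\[\Sigma K\to W\to E\to\fib(c)\to\Sigma K\]
which is nonzero on $\pi_1$, and hence invertible. Then $\fib(c)\to\Sigma K$ has a section, so $c=0$. This contradicts the choice of $c$.
\end{proof}

\end{document}
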